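# Half-harmonic maps of small energy and a systolic inequality for free boundary minimal discs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be a closed $k$-dimensional submanifold of $\mathbb R^m$. We prove that there is a non-constant $1/2$-harmonic map $S^1\to N$ of Morse index at most $k-1$ and of energy at most
$$k^2(k+1)^2\,\mathrm{Vol}(N)^{2/k}.$$
Equivalently, $N$ supports a branched free boundary minimal disc of at most this area. No assumption is made on the curvature, the topology or the codimension of $N$. This is the analogue, for $1/2$-harmonic maps, of the bound on the shortest closed geodesic asked for by Gromov. It follows from a stronger estimate by the filling radius. For surfaces in $\mathbb R^3$ we obtain the optimal bound $\mathrm{Area}(N)/4$, with equality only for round spheres.

## 1 Introduction

We study maps $u$ from the circle into a smooth closed connected submanifold $N\subset\mathbb R^m$, of dimension $k\ge1$, which solve
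$$P^T(u)\,\Delta^{1/2}u=0. \tag{1}$$
Here $\Delta^{s}$ is the multiplier of symbol $|\xi|^{2s}$ and $P^T(z)$ is the orthogonal projection onto $T_zN$. These *$1/2$-harmonic maps* are the critical points in $H^{1/2}(S^1,N)$ of
$$E(u)=\frac12\int_{S^1}|\Delta^{1/4}u|^2=\frac12\int_{\mathbb D}|\nabla\tilde u|^2,$$
where $\tilde u$ is the harmonic extension of $u$ to the unit disc $\mathbb D$.

Da Lio and Rivière [DR] proved that weak solutions of (1) are Hölder continuous. They are in fact smooth, and $\tilde u$ is weakly conformal (see [DP]). A non-constant solution is therefore the boundary of a branched minimal disc which meets $N$ orthogonally along its boundary, and $E(u)$ is the area of this disc. The interior of the disc is allowed to cross $N$.

Non-constant solutions always exist. This is due to Struwe [St] for spheres embedded in $\mathbb R^3$ and to Fraser [Fr] in general. Their least energy is a basic constant of the theory, since it is the least energy that a bubble can carry. We set
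$$A_i(N)=\inf\{E(u):\ u\text{ is a non-constant solution of (1) of Morse index}\le i\}.$$
The infimum is attained when it is finite (Lemma A.1).

Equation (1) is a non-local version of the closed geodesic equation. Gromov [G] asked whether every closed Riemannian $k$-manifold has a closed geodesic of length at most $C_k\mathrm{Vol}^{1/k}$. This holds for essential manifolds [G] and for the two-sphere [C]. No such bound is known for spheres of dimension $k\ge3$. Our first result answers the corresponding question for (1), for every $N$.

**Theorem 1.1.** *There is a non-constant $1/2$-harmonic map $u:S^1\to N$ of Morse index at most $k-1$ such that*
$$E(u)\le k^2(k+1)^2\,\mathrm{Vol}(N)^{2/k}.$$

The solutions of (1) depend on the embedding, but the bound depends only on the induced metric. It is a consequence of the next theorem, whose constant does not even involve the dimension of $N$. Filling radii are taken with $\mathbb Z_2$ coefficients; the definition is recalled in Section 4.

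**Theorem 1.2.** *Let $Z$ be a closed connected Riemannian manifold of dimension $j\ge1$. Let $f:Z\to N$ be $1$-Lipschitz for the intrinsic distances, with $f_*[Z]\neq0$ in $H_j(N;\mathbb Z_2)$. Then*
$$A_{j-1}(N)\le 4(j+1)^2\,\mathrm{FillRad}(Z)^2 .$$

**Corollary 1.3.**

(i) *If $Z$ is a closed $j$-manifold, $j\ge1$, and $f:Z\to N$ is smooth with $f_*[Z]\ne0$ in $H_j(N;\mathbb Z_2)$, then $A_{j-1}(N)\le j^2(j+1)^2\,\mathrm{Vol}_j(f)^{2/j}$.*

(ii) *$A_{k-1}(N)\le\frac49(k+1)^2\,\mathrm{diam}(N)^2$, where the diameter is intrinsic.*

(iii) *If all intrinsic balls of some radius $\rho$ in $N$ have volume less than $2\rho^k/k!$, then $A_{k-1}(N)\le4(k+1)^2\rho^2$.*

Theorem 1.1 is (i) with $f$ the identity. For $k=1$ its optimal form is the classical isoperimetric inequality $A_0(N)\le \mathrm{Length}(N)^2/4\pi$. Our second main result is the optimal form for surfaces in $\mathbb R^3$.

**Theorem 1.4.** *Let $N$ be a closed connected surface in $\mathbb R^3$. Then*
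$$A_1(N)\le\tfrac14\,\mathrm{Area}(N),$$
*and equality holds if and only if $N$ is a round sphere.*

The proof of Theorem 1.2 follows the pattern of Gromov's filling argument [G], as developed by Nabutovsky and Rotman [NR1, NR2] and by Sabourau [Sa]. One fills $Z$ by a complex with short edges and tries to push this complex into $N$, one simplex at a time. If there are no small critical points, each step succeeds, and $f_*[Z]$ vanishes.

For the length functional the objects to be contracted are graphs, so the critical points obtained are geodesic nets or geodesic loops. The observation behind the present paper is that **a disc can be attached to another one along an arbitrarily long path in $N$ at no cost in area**. A disc can thus be contracted freely while it remains attached to the part of the complex already treated (Lemma 3.2). Only single discs ever have to be contracted, and the only obstruction to contracting them is a smooth solution of (1).

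*Remark 1.* The intrinsic diameter in (ii) cannot be replaced by the Euclidean one. Let $N_q=\{(e^{i\theta},e^{iq\theta})/\sqrt2\}\subset S^3$, with $q\ge1$. For a non-constant solution $u$, the Hopf lemma applied to $|\tilde u|^2$ gives $\partial_r\tilde u\ne0$ on $S^1$. Hence $u'\neq0$ by conformality, so $u$ covers $N_q$ and $E(u)\ge\pi(1+q)/2$.

*Remark 2.* We do not claim that the constants in Theorems 1.1 and 1.2 are optimal. The method does not answer Gromov's question for closed geodesics.

We now compare with earlier work. The min-max theories of Fraser [Fr], Laurain and Petrides [LP] and Lin, Sun and Zhou [LSZ] produce free boundary discs whose area is controlled by the width of a given family of discs. They do not estimate it by the intrinsic geometry of $N$. Curvature-free bounds in arbitrary dimension are known for geodesic loops [Sa], geodesic nets [NR1] and the components of sweepouts by curves [NRS]. For stationary varifolds there are bounds involving homological filling functions [NR2]; see [ZZ] for the free boundary setting. To our knowledge, Theorem 1.1 is the first bound by volume alone, in all dimensions and codimensions, for a minimal surface of prescribed topological type.

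The plan is the following.

- Section 2 fixes the notation.
- Section 3 contracts families of discs of area less than $A_i(N)$.
- Section 4 proves Theorem 1.2 and Corollary 1.3.
- Section 5 proves Theorem 1.4.
- Appendix A contains the blow-up argument, which is where the regularity theorem of [DR] is used.

## 2 Preliminaries: energy, area and tame families

Let $P^N=\mathrm{Id}-P^T$, let $\mathrm{II}$ be the second fundamental form of $N$, and let $\Pi$ be the nearest point projection onto $N$. For small $\eta$ we denote by $O=O_\eta$ the open $\eta$-neighbourhood of $N$. It deformation retracts onto $N$.

**The penalized energy.** In the spirit of Sacks and Uhlenbeck [SU], for $\varepsilon\ge0$ and $u\in H^1(S^1,N)$ we set
$$E_\varepsilon(u)=E(u)+\frac\varepsilon2\int_{S^1}|u'|^2 .$$
The critical points solve $P^T(u)(\Delta^{1/2}u-\varepsilon u'')=0$. They are smooth, by an elementary bootstrap if $\varepsilon>0$ and by [DR, DP] if $\varepsilon=0$. The Morse index of a critical point $u$ is the index of the form
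$$H_{u,\varepsilon}(\zeta)=\int |\Delta^{1/4}\zeta|^2+\varepsilon|\zeta'|^2+(\Delta^{1/2}u-\varepsilon u'')\cdot \mathrm{II}(\zeta,\zeta) \tag{2}$$
on smooth fields $\zeta$ tangent to $N$ along $u$.

**Squares.** Let $Q=[0,1]^2$, with coordinates $(s,t)$. The elements of the Banach space $\mathcal B=C^0\cap W^{1,2}(Q,\mathbb R^m)$ are called *squares*. The area
$$|U|=\int_Q|\partial_sU\wedge\partial_tU|$$
is continuous on $\mathcal B$. It is invariant under bi-Lipschitz changes of variables and is at most $\frac12\int|\nabla U|^2$.

The *bottom* and the *top* of $U$ are the paths $U(\cdot,0)$ and $U(\cdot,1)$. We write $\overline U(s,t)=U(s,1-t)$. If the top of $U$ is the bottom of $V$, then $U*V$ is the concatenation in the variable $t$, and $|U*V|=|U|+|V|$.

To a Lipschitz path $\gamma:[0,1]\to\mathbb R^m$ we associate two squares:
$$W(\gamma)(s,t)=\gamma((1-t)s),\qquad C(\gamma)(s,t)=\begin{cases}\gamma(0)+\frac st\,(\gamma(t)-\gamma(0)),&s< t,\\ \gamma(s),&s\ge t.\end{cases}$$
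Both have bottom $\gamma$. The square $W(\gamma)$ has constant top and zero area. The square $C(\gamma)$ has constant left and right sides, and its top is the linearly parametrized chord of $\gamma$. Moreover
$$|C(\gamma)|\le\frac12\int_0^1|\gamma(t)-\gamma(0)|\,|\gamma'(t)|\,dt. \tag{3}$$

**Tame families.** A map is *tame* if it is Lipschitz and semialgebraic. A family of squares $(T_x)_{x\in X}$, with $X$ a compact polyhedron, is tame if it is tame as a map on $X\times Q$. All the operations above preserve tameness.

**Lemma 2.1.** *A tame family is a continuous map $X\to\mathcal B$.*

*Proof.* By cell decomposition [BCR], each component of $\partial_sT_x(\cdot,t)$ is piecewise monotone, with a number of pieces bounded independently of $(x,t)$. It is also uniformly bounded, so its total variation is uniformly bounded. An integration by parts gives
$$\int_0^1|\partial_s(T_x-T_y)|^2\,ds\le C\,\|T_x-T_y\|_\infty .$$
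The same argument applies to $\partial_t$. $\square$

## 3 Contraction of families of small discs

**Proposition 3.1.** *For every $\lambda>1$ there is $\eta>0$ such that $O=O_\eta$ has the following property. Let $X$ be a compact polyhedron of dimension at most $i$. Let $T:X\to\mathcal B$ be continuous, with $T_x(\partial Q)\subset O$, and let $a$ be a real number with*
$$\lambda\max_x|T_x|<a\le A_i(N).$$
*Then there is a homotopy $T_{x,\tau}$, $0\le\tau\le1$, from $T$ to a family of constant squares, such that*
$$T_{x,\tau}(\partial Q)\subset O,\qquad |T_{x,\tau}|<a. \tag{4}$$
*If $T$ is tame, the homotopy can be chosen tame.*

*Proof.* The conditions (4) are open in $\mathcal B$. In Steps 1–3 we identify $Q$ with $\overline{\mathbb D}$ by a bi-Lipschitz map.

**Step 1: moving the boundary into $N$.** Choose a smooth function $0\le\chi\le1$ with $\chi(d)=1$ for $d\le\eta$, $\chi(d)=0$ for $d\ge\sqrt\eta$, and $d\,|\chi'(d)|\le C/|\log\eta|$. The map
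$$\Psi(y)=y+\chi(\mathrm{dist}(y,N))\,(\Pi(y)-y)$$
equals $\Pi$ on $O$ and satisfies $|D\Psi|\le1+C\sqrt\eta+C/|\log\eta|$. We fix $\eta$ so that $|D\Psi|^2\le\lambda$.

Using a partition of unity on $X$ and a short linear homotopy, we may assume that $T$ is continuous with values in $C^\infty(\overline{\mathbb D})$. Composing with $(1-\tau)\mathrm{Id}+\tau\Psi$, we reach a family with $T_x(\partial\mathbb D)\subset N$ and $|T_x|<a$.

**Step 2: from area to energy.** This is Morrey's argument with parameters, as in [CM]. Let $h_0$ be the flat metric on $\overline{\mathbb D}$. For small $\delta>0$ the metrics $h_x=T_x^*g_{\mathbb R^m}+\delta h_0$ have area less than $a$.

For each smooth metric $h$ there is a unique orientation preserving conformal diffeomorphism $\varphi_h:(\overline{\mathbb D},h_0)\to(\overline{\mathbb D},h)$ fixing three given boundary points. It depends continuously on $h$ in the $C^\infty$ topology [ES]. We precompose $T_x$ with $\varphi_{(1-\tau)h_0+\tau h_x}$. The area does not change, and at $\tau=1$ the Dirichlet energy is at most $\mathrm{Area}(h_x)<a$.

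A linear homotopy now replaces each map by the harmonic extension of its boundary value $u_x$, without increasing the energy. The map $x\mapsto u_x\in H^1(S^1,N)$ is continuous, and $E(u_x)<a$.

**Step 3: Morse theory.** Fix $a'$ with $\max E(u_x)<a'<a$. For small $\varepsilon>0$ we have $E_\varepsilon(u_x)<a'$ for all $x$. Since $a'<A_i(N)$, Lemma A.1 shows that, for small $\varepsilon$, every critical point of $E_\varepsilon$ with $0<E_\varepsilon\le a'$ has index at least $i+1$. Fix such an $\varepsilon$.

On the complete Hilbert manifold $H^1(S^1,N)$, the functional $E_\varepsilon$ is a multiple of the energy of closed curves plus a compact quadratic form. So it satisfies the Palais–Smale condition, and its Hessians are Fredholm.

Let $\delta'>0$. A $C^2$-small perturbation [MP] makes the critical points between the levels $\delta'/2$ and $a'$ non-degenerate, still of index at least $i+1$. Crossing these levels attaches cells of dimension greater than $\dim X$. Hence $(u_x)$ can be deformed, within $\{E_\varepsilon<a\}$, into $\{E_\varepsilon<\delta'\}$. This use of the index goes back to [MM].

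If $\delta'\ll\varepsilon$, the resulting loops have small $H^1$ seminorm. The homotopy $\Pi((1-\tau)u+\tau u(\theta_0))$, with $\theta_0\in S^1$ fixed, contracts them with $E<a$. Taking harmonic extensions, we obtain a homotopy satisfying (4).

**Step 4: tameness.** Triangulate $X\times[0,1]$ finely. At each vertex replace the square by a polynomial close to it in $\mathcal B$, keeping the constants over $X\times\{1\}$, and interpolate linearly. Precede this homotopy by the linear one from $T$ to its approximation. The result is tame if $T$ is, and it satisfies (4). $\square$

From now on $O$ is the neighbourhood associated with $\lambda$. Let $J$ be the union of the left, bottom and right sides of $Q$. A *strip* is a square whose top lies in $O$.

**Lemma 3.2.** *Let $S$ and $R$ be tame families of strips over $X$, with $\dim X\le i$, which agree on $J$. Assume that $|S_x|\le a_S$, $|R_x|\le a_R$ and*
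$$\lambda(a_S+a_R)<a\le A_i(N).$$
*Then there is a tame homotopy from $S$ to $R$, fixed on $J$, through strips of area less than $a+a_R$.*

*Proof.* We omit $x$ from the notation. After a piecewise linear homeomorphism of $Q$, the fixed part $J$ becomes the bottom side, and the other three sides are required to stay in $O$.

The square $T=\overline R*S$ maps $\partial Q$ into $O$ and has area at most $a_S+a_R$. Put $R^\tau(s,t)=R(s,\tau t)$. Up to a reparametrization in $t$, the squares $R^\tau*\overline{R^\tau}*S$ join $S$ to $R*T$. Their area is at most $a_S+2a_R<a+a_R$.

Let $T_\tau$ be the tame contraction of $T$ given by Proposition 3.1. Its bottom $\beta_\tau$ is a path in $O$, and $\beta_0$ is the top of $R$. Put $V_\tau(s,t)=\beta_{\tau t}(0)$ and
$$G_\tau=R*W(\beta_0)*V_\tau*\overline{W(\beta_\tau)}*T_\tau. \tag{5}$$
The three middle factors take values in $O$ and have zero area. So $G_\tau$ has the prescribed bottom, its other sides lie in $O$, and $|G_\tau|<a_R+a$.

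The square $V_0$ is constant. Cancelling $W(\beta_0)$ against its reverse, as above, we join $G_0$ to $R*T$ without changing the area. Since $T_1$ is constant, $G_1$ consists of $R$ followed by a square of zero area with values in $O$. Removing this square progressively from the top joins $G_1$ to $R$. All these homotopies are tame. $\square$

## 4 Construction of a chain map: the proof of Theorem 1.2

Embed $Z$ isometrically in $L^\infty(Z)$ by $z\mapsto \mathrm{dist}(z,\cdot)$. The filling radius $\mathrm{FillRad}(Z)$ is the infimum of the numbers $\rho$ such that $[Z]$ bounds mod $2$ in the $\rho$-neighbourhood of $Z$.

**Proof of Theorem 1.2.** Let $r>2\,\mathrm{FillRad}(Z)$, and suppose for a contradiction that
$$A_{j-1}(N)\ge(j+1)^2r^2. \tag{6}$$
Fix $\lambda$ with $0<\lambda-1<\frac1{2(j+1)^2}$, and let $O$ be the corresponding neighbourhood.

**Step 1: the filling.** Choose $\rho$ with $\mathrm{FillRad}(Z)<\rho<r/2$. There is a finite simplicial complex $K$ of dimension $j+1$, containing a triangulation $L$ of $Z$, such that $[L]$ bounds mod $2$ in $K$ and the embedding of $Z$ extends to a map from $K$ into the $\rho$-neighbourhood.

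Subdivide $K$ finely. Send each vertex to a point of $Z$ at distance less than $\rho$ from its image, fixing the vertices of $L$, and then apply $f$. Extend affinely on each simplex. This gives a map $F:K\to\mathbb R^m$ with two properties.

- The images of two adjacent vertices are joined by a path of length less than $r$ in $N$, hence by a polygonal path of length less than $r$ in $O$. In particular each convex set $F(\sigma)$ has diameter less than $r$.
- $F(L)\subset O$, and $F|_L$ is homotopic to $f$ in $O$. Hence $F_*[L]\ne0$ in $H_j(O;\mathbb Z_2)$.

**Step 2: the strips.** We use Adams' description of a simplex by a cube of paths [A]. Identify the vertices of $K$ with distinct real numbers. For a simplex $\sigma=(v_0<\dots<v_d)$ with $d\ge1$, put
$$G_\sigma=[0,1]^{d-1},\qquad I_\sigma=[v_0,v_d].$$
We identify $I_\sigma\times[0,1]$ with $Q$ affinely.

**Claim.** *For every simplex $\sigma$ of $K$ of dimension $d\ge1$ there is a tame family of strips $S_\sigma(g):I_\sigma\times[0,1]\to\mathbb R^m$, $g\in G_\sigma$, with the following properties.*

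(a) *The left and right sides of $S_\sigma(g)$ are the constants $F(v_0)$ and $F(v_d)$. Its bottom is a path in $F(\sigma)$ of length at most $dr$. If $d=1$, the bottom is the linearly parametrized chord.*

(b) *If $g_b=0$, then $S_\sigma(g)=S_{\sigma\setminus v_b}(g_1,\dots,\widehat{g_b},\dots,g_{d-1})$.*

(c) *If $g_b=1$, then $S_\sigma(g)$ equals $S_{(v_0,\dots,v_b)}(g_1,\dots,g_{b-1})$ over $[v_0,v_b]$ and $S_{(v_b,\dots,v_d)}(g_{b+1},\dots,g_{d-1})$ over $[v_b,v_d]$.*

(d) *$|S_\sigma(g)|\le r^2/4$ if $d=1$, and $|S_\sigma(g)|\le d^2r^2$ in general.*

(e) *If $\sigma\subset L$, then $S_\sigma(g)$ does not depend on $t$.*

**Proof of the claim.** For an edge of $L$ we take the chord, constant in $t$. For any other edge we take $\overline{C(\gamma)}$, where $\gamma$ is the polygonal path of Step 1. By (3) its area is at most $\frac12\int_0^r\ell\,d\ell=r^2/4$.

Let $2\le d\le j+1$, and assume the claim in lower dimensions. The rules (b) and (c) define $S_\sigma(g)$ for $g\in\partial G_\sigma$. They agree where several of them apply. Indeed, by induction each rule amounts to deleting all vertices with $g_b=0$, cutting at all vertices with $g_b=1$, and juxtaposing the strips of the resulting faces.

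This family over $\partial G_\sigma$ is tame and satisfies (a). Since $b^2+(d-b)^2\le(d-1)^2+1$ for $1\le b\le d-1$, its areas are at most
$$a_S=\tfrac12r^2\quad(d=2),\qquad a_S=\big((d-1)^2+1\big)r^2\quad(d\ge3).$$

Let $\gamma(g)$ be the bottom of $S_\sigma(g)$ for $g\in\partial G_\sigma$. Let $g_*$ be the centre of $G_\sigma$, and let $\gamma_*$ be the chord from $F(v_0)$ to $F(v_d)$. We extend $\gamma$ to $G_\sigma$ by
$$\gamma\big(g_*+\theta(g-g_*)\big)=\theta\gamma(g)+(1-\theta)\gamma_*,\qquad 0\le\theta\le1.$$
These paths lie in $F(\sigma)$ and have length at most $dr$. If $\sigma\subset L$, they lie in $O$, and we set $S_\sigma(g)(s,t)=\gamma(g)(s)$.

If $\sigma\not\subset L$, consider the tame family of strips
$$R(g)=C(\gamma(g))*S_{(v_0,v_d)},\qquad g\in G_\sigma .$$
It satisfies (a), and for $g\in\partial G_\sigma$ it agrees with $S_\sigma(g)$ on $J$. By (3),
$$|R(g)|\le a_R:=\Big(\frac d2+\frac14\Big)r^2 .$$
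We have $a_S+2a_R=3r^2$ if $d=2$, and $a_S+2a_R=(d^2-d+\frac52)r^2$ if $d\ge3$. In both cases $a_S+2a_R\le(d^2-\frac12)r^2$. Put $a=d^2r^2-a_R$. The choice of $\lambda$ and (6) give
$$\lambda(a_S+a_R)<a\le A_{j-1}(N).$$

Since $\dim\partial G_\sigma=d-2\le j-1$, Lemma 3.2 applies. It gives a tame homotopy from $S_\sigma|_{\partial G_\sigma}$ to $R|_{\partial G_\sigma}$, fixed on $J$, through strips of area less than $d^2r^2$. We use this homotopy on a collar of $\partial G_\sigma$, and a rescaled copy of $R$ on the remaining smaller cube. This defines $S_\sigma$ and proves the claim. $\square$

**Step 3: the chain map.** We use compactly supported rectifiable chains mod $2$ in $O$ with rectifiable boundary [Fe, 4.2.26 and 4.4]. Their homology is $H_*(O;\mathbb Z_2)$. A $p$-chain supported in a semialgebraic set of dimension less than $p$ is zero.

For a vertex $v$ let $\Phi(v)=F(v)$. For $d\ge1$ let $\Phi(\sigma)$ be the push-forward of the $d$-dimensional box $G_\sigma\times I_\sigma$ by the map
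$$(g,s)\longmapsto S_\sigma(g)(s,1)\in O .$$
We check that $\partial\Phi(\sigma)=\Phi(\partial\sigma)$. This is clear for $d=1$. For $d\ge2$ the faces of the box contribute as follows.

- The faces $s=v_0$ and $s=v_d$ are mapped to points, and contribute nothing.
- By (b), the face $g_b=0$ contributes $\Phi(\sigma\setminus v_b)$.
- By (c), the face $g_b=1$ splits into two parts, whose images have dimension at most $b$ and $d-b$. The first contributes only when $b=d-1$, and then gives $\Phi(\sigma\setminus v_d)$. The second contributes only when $b=1$, and then gives $\Phi(\sigma\setminus v_0)$.

So $\Phi$ is a chain map. Since $[L]$ bounds in $K$, the cycle $\Phi[L]$ bounds in $O$.

On the other hand, let $\sigma\subset L$. By (a) and (e), $\Phi(\sigma)$ is supported in the convex set $F(\sigma)\subset O$. By the acyclic carrier theorem, $\Phi$ and $F_\#$ are chain homotopic on $L$. Hence $\Phi[L]$ represents $F_*[L]\neq0$.

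This contradiction shows that (6) fails for every $r>2\,\mathrm{FillRad}(Z)$, which proves Theorem 1.2. $\square$

**Proof of Corollary 1.3 and of Theorem 1.1.** Gromov's filling radius inequality [G], with the constant of Nabutovsky [N, Theorem 1.2], reads
$$\mathrm{FillRad}(Z)\le\frac j2\,\mathrm{Vol}(Z)^{1/j}.$$
For (i), pass to a component of $Z$ whose class has non-zero image. Give it the metric $f^*g_N+\delta h$, with $h$ any fixed metric. Apply Theorem 1.2 and let $\delta\to0$.

For (ii) and (iii) take $Z=N$ and $f=\mathrm{Id}$. Katz [K] proved that $\mathrm{FillRad}(N)\le\frac13\mathrm{diam}(N)$. Under the hypothesis of (iii) one has $\mathrm{FillRad}(N)\le\rho$, by the theorem of Guth [Gu] in the form [N, Theorem 1.1].

Theorem 1.1 follows from (i), since $A_{k-1}(N)$ is attained. $\square$

## 5 Surfaces in $\mathbb R^3$: the proof of Theorem 1.4

Suppose first that $N$ is not a topological sphere. By the inequality of Hebda and Burago–Zalgaller [BZ], it has a non-contractible closed geodesic $u$ of length $\ell$ with $\ell^2\le2\,\mathrm{Area}(N)$. The harmonic extension of $u$ has area at most $E(u)\le\frac12\int|u'|^2=\ell^2/4\pi$, and $u$ cannot be contracted in $O$. Proposition 3.1, with $X$ a point and $\lambda\to1$, gives
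$$A_1(N)\le A_0(N)\le\frac{\mathrm{Area}(N)}{2\pi}<\frac{\mathrm{Area}(N)}4 .$$

From now on $N$ is a topological sphere, with unit normal $\nu$. For almost every $e\in S^2$ the height $h_e(x)=e\cdot x$ is a Morse function on $N$ with distinct critical values. Fix such an $e$, and call the planes orthogonal to $e$ *horizontal*. Each component $\gamma$ of a regular level set is a horizontal Jordan curve. Let $\alpha(\gamma)$ be the area that it encloses in its plane, and let $\alpha(e)=\sup_\gamma\alpha(\gamma)$.

**Lemma 5.1.** $A_1(N)\le\alpha(e)$.

*Proof.* Otherwise choose $a>\alpha(e)$ and $\lambda>1$ with $\lambda^2a<A_1(N)$. We write $\sim$ for homology mod $2$ in $O$. A square $U$ is *small* if $U(\partial Q)\subset O$ and $|U|<a$.

**Step 1: caps.** By Proposition 3.1, a small square $U$ is joined to a constant by a path of squares with boundary in $O$ and area less than $\lambda a$. The boundary curves sweep out a disc $\mathrm{cap}(U)$ in $O$, which has the same boundary as $U$.

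Up to $\sim$, this disc does not depend on the path. Indeed, two such paths, together with a path of constants, form a loop of squares of area less than $\lambda a$. By Proposition 3.1 with $X=S^1$, this loop is homotopic to a loop of constants. So the torus swept out by the boundaries is null-homologous.

Caps have two properties.

(A) *If $U_\tau$ is a path of small squares, then $\mathrm{cap}(U_0)+\mathrm{cap}(U_1)$ is homologous to the annulus swept out by their boundaries.*

(B) *If $U=U^1*U^2$ is small and the common side lies in $O$, then $\mathrm{cap}(U)\sim\mathrm{cap}(U^1)+\mathrm{cap}(U^2)$.*

Property (A) follows from the independence of the path. For (B) we may assume, by (A) and approximation, that $U$ is tame. Choose $a_l>\lambda|U^l|$ with $a_1+a_2<\lambda a$, and tame contractions $T^l_\tau$ of $U^l$ of area less than $a_l$.

Let $\beta^1_\tau$ be the top of $T^1_\tau$ and $\beta^2_\tau$ the bottom of $T^2_\tau$. Let $V_\tau$ be the square, independent of $s$, which follows the initial points of these paths from $\beta^1_\tau(0)$ back to $\beta^1_0(0)=\beta^2_0(0)$ and on to $\beta^2_\tau(0)$. As in (5), consider
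$$T^1_\tau*W(\beta^1_\tau)*V_\tau*\overline{W(\beta^2_\tau)}*T^2_\tau .$$
This square has area less than $\lambda a$. Its boundary consists of the boundaries of $T^1_\tau$ and $T^2_\tau$, joined by a path traversed twice. At $\tau=0$ it reduces to $U$ by a cancellation, and at $\tau=1$ it shrinks to a constant along a curve. These last two homotopies move the boundary only along curves. This proves (B).

**Step 2: horizontal curves.** Let $\gamma\subset O$ be a smooth horizontal Jordan curve enclosing area less than $a$. We define $\mathrm{cap}(\gamma)$ using any bi-Lipschitz parametrization of the enclosed region.

Let $P\subset O$ be a horizontal disc or pair of pants whose outer boundary encloses area less than $a$. We claim that
$$P+\sum_{\gamma\subset\partial P}\mathrm{cap}(\gamma)\sim0. \tag{7}$$
A disc can be contracted within itself, which gives (7). For a pair of pants, cut the enclosed region along an arc in $P$ which separates the two holes, and apply (B). Then shrink each half onto its hole and apply (A).

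**Step 3: induction on the critical points.** Let $D\subset N$ be a disc bounded by a component of a regular level set. We show that
$$D+\mathrm{cap}(\partial D)\sim0, \tag{8}$$
by induction on the number of critical points in $D$.

Move $\partial D$ into $D$ through regular level components, until it is close to a critical component $\Gamma$. By (A) this does not change the class in (8). If $\Gamma$ is a local extremum, then $D$ is now contained in a small ball of $O$, and (8) follows from (7).

Otherwise $\Gamma$ is a horizontal figure eight. Then $D=P_N\cup D_1\cup D_2$, where $P_N$ is a thin pair of pants around $\Gamma$ bounded by level components, and the discs $D_1,D_2$ contain fewer critical points than $D$.

Let $Y\subset O$ be a neighbourhood of $\Gamma$ which deformation retracts onto $\Gamma$. Let $P$ be a thin regular neighbourhood of $\Gamma$ in its plane. At the double point, $N$ is tangent to this plane. So the three boundary curves of $P_N$, like those of $P$, are the smoothings of the two lobes of $\Gamma$ and of their union.

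If $P_N$ and $P$ are thin enough, they lie in $Y$, and corresponding boundary curves are isotopic in $Y$ through horizontal Jordan curves enclosing area less than $a$. By (A) and (7), the cycle
$$P_N+\mathrm{cap}(\partial D)+\mathrm{cap}(\partial D_1)+\mathrm{cap}(\partial D_2)$$
is homologous to a cycle in $Y$. It is therefore null-homologous, as $H_2(Y;\mathbb Z_2)=0$. Adding (8) for $D_1$ and $D_2$, we obtain (8) for $D$.

Finally, a regular level component bounds two discs $D$ and $D'$ in $N$. Adding (8) for both gives $N\sim0$, which is false. $\square$

**Proof of Theorem 1.4 continued.** Let $\gamma$ be a regular level component, bounding the discs $D$ and $D'$. Stokes' theorem gives
$$2\alpha(\gamma)=\Big|\int_D\nu\cdot e\Big|+\Big|\int_{D'}\nu\cdot e\Big|\le\int_N|\nu\cdot e|. \tag{9}$$
The mean of $|\nu\cdot e|$ over $e\in S^2$ is $\frac12$. Averaging Lemma 5.1 and (9) over $e$, we obtain $A_1(N)\le\frac14\mathrm{Area}(N)$.

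Suppose that $N$ is not round. Then there are a non-umbilic point $x$ and a unit vector $e_0\in T_xN$ which is not a principal direction. The functions $h_{e_0}$ and $\nu\cdot e_0$ have independent differentials at $x$. So there is $\delta>0$ such that, for all $e$ near $e_0$, the functions $h_e$ and $\nu\cdot e$ are coordinates on a box
$$\{|h_e-h_e(x)|<\delta,\ |\nu\cdot e|<\delta\}$$
around $x$.

Any level component misses one of the two half-boxes $\{\pm(h_e-h_e(x))>0\}$, and this half-box lies in $D$ or in $D'$. On it, the positive and the negative part of $\nu\cdot e$ both have integral at least some fixed $c>0$. Hence (9) improves by $2c$ for almost all $e$ near $e_0$, and the averaged inequality is strict.

Finally let $N$ be the unit sphere and $u$ a non-constant solution of (1). Then $\partial_r\tilde u=|u'|\,u$ on $S^1$, so $2E(u)$ is the length $\ell$ of $u$. Carleman's isoperimetric inequality for minimal discs, $\ell^2\ge4\pi E(u)$, gives $E(u)\ge\pi=\frac14\mathrm{Area}(N)$. So equality holds for round spheres. $\square$

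## Appendix A. Blow-up estimates for the penalized energy

**Lemma A.1.** *Let $\varepsilon_n\ge0$ tend to $0$. Let $u_n$ be non-constant critical points of $E_{\varepsilon_n}$ of index at most $i$, with $E(u_n)$ bounded. Then there is a non-constant $1/2$-harmonic map $u:S^1\to N$ of index at most $i$ with $E(u)\le\liminf E(u_n)$.*

*Proof.* We regard maps on $S^1$ as periodic maps on $\mathbb R$. Then
$$\Delta^{1/2}u(x)=\frac1\pi\,\mathrm{p.v.}\!\int_{\mathbb R}\frac{u(x)-u(y)}{|x-y|^2}\,dy,\qquad E(u)=\frac1{4\pi}\int_{\text{period}}\int_{\mathbb R}\frac{|u(x)-u(y)|^2}{|x-y|^2}\,dy\,dx .$$
On $N\times N$ the map $B(z,z')=P^N(z)(z-z')$ satisfies $|B|\le C|z-z'|^2$ and $|dB|\le C|z-z'|$. The Euler–Lagrange equation can be written
$$\Delta^{1/2}u-\varepsilon u''=q(u)-\varepsilon\,\mathrm{II}(u',u'),\qquad q(u)(x)=\frac1\pi\int_{\mathbb R}\frac{B(u(x),u(x+h))}{h^2}\,dh. \tag{10}$$
We may assume that $E(u_n)$ converges, and we pass to further subsequences without comment.

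**Step 1: rescaling.** Multiplying (10) by $u-u(0)$ and integrating gives $E_\varepsilon(u)\le C\,\mathrm{osc}(u)\,E_\varepsilon(u)$. Hence $M_n=\max|u_n'|\ge c>0$. After a translation the maximum is attained at $0$. Put
$$v_n(x)=u_n(x/M_n),\qquad \kappa_n=\varepsilon_nM_n .$$
Then $|v_n'|\le1=|v_n'(0)|$, and $v_n$ solves (10) with $\kappa_n$ in place of $\varepsilon$.

**Step 2: $v_n$ is bounded in $C^{1,1/2}(\mathbb R)$.** Clearly $|q(v_n)|\le C$. If $|x-x'|=\delta\le1$, then
$$|B(v_n(x),v_n(x+h))-B(v_n(x'),v_n(x'+h))|\le C\min(h^2,\ \delta|h|,\ \delta).$$
Integrating in $h$ shows that $q(v_n)$ is bounded in $C^{0,1/2}(\mathbb R)$.

Let $P_l$ be the Littlewood–Paley projection to frequencies $|\xi|\simeq2^l$, $l\ge0$. On this annulus the multiplier $(2^l+\kappa4^l)/(|\xi|+\kappa\xi^2)$ satisfies symbol bounds uniformly in $\kappa\ge0$. So (10) gives
$$\|P_lv_n\|_\infty\le C\,\frac{2^{-l/2}+\kappa_n}{2^l+\kappa_n4^l}\le C\,2^{-3l/2},$$
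which is the desired bound.

Thus $v_n\to v$ in $C^{1,1/4}_{loc}$, with $|v'(0)|=1$. Moreover $\Delta^{1/2}v_n\to\Delta^{1/2}v$ and $q(v_n)\to q(v)$ locally uniformly.

If $M_n$ stays bounded, then $u_n$ converges in $C^{1,1/4}(S^1)$ to a non-constant solution $u$ of (1), and we go to Step 5. Assume now that $M_n\to\infty$. By Fatou's lemma,
$$E_{\mathbb R}(v):=\frac1{4\pi}\iint_{\mathbb R^2}\frac{|v(x)-v(y)|^2}{|x-y|^2}\,dx\,dy\le\lim E(u_n).$$

**Step 3: $\kappa_n\to0$.** Suppose that $\kappa_n\to\kappa\in(0,\infty]$. Then
$$v''=\mathrm{II}(v',v')+\kappa^{-1}P^T(v)\Delta^{1/2}v, \tag{11}$$
so $v''$ is bounded. For $l\in\mathbb Z$ let $\mu_l=\max_{[l,l+1]}|v'|$. On some subinterval of $[l,l+1]$ of length $c\mu_l$ we have $|v(x)-v(y)|\ge\frac12\mu_l|x-y|$. Hence $\sum\mu_l^4\le CE_{\mathbb R}(v)$, and $v'\in L^4$. This excludes $\kappa=\infty$, for which (11) gives $|v'|\equiv1$.

Let $\kappa<\infty$. We have $q(v)\in L^1\cap L^\infty$ and $\mathrm{II}(v',v')\in L^2$, so $\Delta^{1/2}v-\kappa v''\in L^2$. It follows that $w=v'$ belongs to $L^2$. Multiplying (11) by $w$ gives
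$$\frac\kappa2\,(|w|^2)'=w\cdot\Delta^{1/2}v .$$

We take Fourier transforms at a small $\xi>0$. The left-hand side has modulus $\frac\kappa2\xi\,(\|w\|_{L^2}^2+o(1))$. The transform of $\Delta^{1/2}v$ is $-i\,\mathrm{sgn}(\omega)\hat w(\omega)$. After the symmetrization $\omega\leftrightarrow\xi-\omega$, the right-hand side has modulus
$$\frac1{2\pi}\Big|\int_0^\xi\hat w(\omega)\cdot\hat w(\xi-\omega)\,d\omega\Big|\le\frac{\xi}{2\pi}\int_0^\xi\frac{|\hat w(\omega)|^2}{\omega}\,d\omega .$$
This is $o(\xi)$, because $E_{\mathbb R}(v)<\infty$. So $w=0$, which contradicts $|v'(0)|=1$.

**Step 4: removal of the point at infinity.** By Step 3, $v$ solves (1) on $\mathbb R$. By conformal invariance it corresponds to a non-constant map $u\in H^{1/2}(S^1,N)$ with $E(u)=E_{\mathbb R}(v)$, which solves (1) weakly away from one point $p$.

There are cut-off functions $0\le\chi_l\le1$, equal to $1$ near $p$, which tend to $0$ in $H^{1/2}$. For a smooth $\varphi$, the fields $(1-\chi_l)P^T(u)\varphi$ converge weakly in $H^{1/2}$ to $P^T(u)\varphi$. So $u$ solves (1) weakly on all of $S^1$. It is smooth by [DR, DP].

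**Step 5: the index.** Suppose that $H_{u,0}$ is negative definite on an $(i+1)$-dimensional space of smooth fields $\zeta$.

If $M_n$ is bounded, then (2) and (10) give $H_{u_n,\varepsilon_n}(P^T(u_n)\zeta)\to H_{u,0}(\zeta)$.

If $M_n\to\infty$, we first multiply the fields by $1-\chi_l$ with $l$ large. The form stays negative definite, since it is continuous on $H^{1/2}$. By conformal invariance we obtain compactly supported fields $\zeta$ along $v$, with the same values of the form. The fields $P^T(v_n)\zeta$ have fixed support and converge to $\zeta$ in $C^1$. Extend them periodically. Since $\kappa_n\to0$ and the period tends to infinity, (2) and (10) give $H_{v_n,\kappa_n}(P^T(v_n)\zeta)\to H_{v,0}(\zeta)$.

In both cases $u_n$ has index at least $i+1$ for large $n$, a contradiction. $\square$
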